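\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\vertiii}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1
    \right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\av}{\frac1N\sum_{n=1}^N}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}

\begin{document}

\title[Wiener-Wintner theorems for two commuting transformations]{Wiener-Wintner and return times theorems for two commuting transformations}
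\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Wiener-Wintner double recurrence theorem from two powers of one transformation to two arbitrary commuting transformations. Let $T_1,T_2$ be commuting invertible measure preserving maps of a probability space, and let $f_1,f_2\in L^2$. We show that there is one null set outside of which
\[ \av f_1(T_1^nx)f_2(T_2^nx)\psi(n) \]
converges for every nilsequence $\psi$, and in particular for $\psi(n)=e^{2\pi i nt}$ and all real $t$. Outside the same null set, the sequence $f_1(T_1^nx)f_2(T_2^nx)$ is a good weight for the multiterm return times theorem. If one of the functions is orthogonal to a factor defined by a box seminorm, then the averages tend to $0$ uniformly in the weight. No ergodicity, mixing or distality is assumed.
\end{abstract}

\maketitle

\section{Historical Background}

Bourgain's double recurrence theorem \cite{Bourgain} gives the almost everywhere convergence of
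\begin{equation}\label{double}
\av f_1(T_1^nx)f_2(T_2^nx)
\end{equation}
when $f_1,f_2$ are bounded and $T_1,T_2$ are powers of a single transformation. In 2014, I. Assani, D. Duncan and R. Moore found its Wiener-Wintner form. Below, $\cZ_k$ is the $k$-th Host-Kra factor \cite{HostKra} of a standard ergodic system $(X,\mathcal F,\mu,T)$, and $a,b$ are distinct nonzero integers.

\begin{theorem}[Assani, Duncan, Moore \cite{ADM}]\label{thm:ADM}
Let $f_1,f_2\in L^2(\mu)$. For almost every $x$, the averages
\[ \av f_1(T^{an}x)f_2(T^{bn}x)e^{2\pi i nt} \]
converge for all $t\in\RR$. They tend to $0$ uniformly in $t$ if $f_1$ or $f_2$ is orthogonal to $\cZ_2$.
\end{theorem}

The class of weights was then enlarged. Polynomial phases were treated by Assani and Moore \cite{AM}, and nilsequences by Assani \cite{Assani} and by P. Zorin-Kranich \cite{ZKnil}. Zorin-Kranich \cite{ZKdouble} also proved a return times theorem. These results can be summarized as follows.

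\begin{theorem}[\cite{Assani,ZKnil,ZKdouble}]\label{thm:ZK}
Let $f_1,f_2\in L^\infty(\mu)$. For almost every $x$, the sequence $c_n=f_1(T^{an}x)f_2(T^{bn}x)$ has the following properties.
\begin{enumerate}
\item The averages of $c_n\psi(n)$ converge for every nilsequence $\psi$. If $f_1$ or $f_2$ is orthogonal to $\cZ_{k+1}$, they tend to $0$ uniformly over the nilsequences given by a fixed smooth function on a $k$-step nilmanifold.
\item For every measure preserving system $(Y,\nu,R)$ and every $h\in L^\infty(\nu)$, the averages of $c_nh(R^ny)$ converge for $\nu$-a.e. $y$.
\end{enumerate}
\end{theorem}

For the linear sequences $c_n=f(T^nx)$, statement (2) is Bourgain's return times theorem \cite{BFKO}. D. Rudolph \cite{Rudolph} showed that in this linear case it can be iterated any number of times, and Zorin-Kranich \cite{ZKcubes} added nilsequence weights to Rudolph's theorem. More recently, J. Fornal and B. Krause \cite{FK} proved double recurrence with arithmetic weights, including along the primes, and the preprint \cite{OAImixing} treats longer unweighted averages for mixing systems. Both concern powers of one transformation.

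For general commuting $T_1,T_2$, the averages \eqref{double} converge in norm by a theorem of J.-P. Conze and E. Lesigne \cite{CL}. Their pointwise convergence has been a long-standing problem. It is known for distal systems \cite{DS}, and there are norm-variation estimates \cite{DKST} and pointwise theorems for polynomial iterates of distinct degrees \cite{KMPWW}. The singular integral that corresponds to \eqref{double} is the triangular Hilbert transform. Maximal and variational bounds for it were obtained in 2026 in the OpenAI preprints \cite{OAImax,OAIvar}, by a method that we will use.

\section{Introduction}

The purpose of this paper is to prove Theorems \ref{thm:ADM} and \ref{thm:ZK}, together with the multiterm version of the latter, for any two commuting transformations. The Host-Kra factors are replaced by factors that come from the box seminorms of B. Host \cite{Host}.

\begin{mydef}\label{def:box}
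Let $R_1,R_2,\dots$ be commuting measure preserving transformations of $(X,\mathcal F,\mu)$, and let $\mathcal I(R)$ be the $\sigma$-algebra of $R$-invariant sets. For real $f\in L^\infty(\mu)$, put $\vertiii{f}_{R_1}=\|\expec(f|\mathcal I(R_1))\|_2$ and
\begin{equation}\label{box}
\vertiii{f}_{R_1,\dots,R_{d+1}}^{2^{d+1}}=\lim_{H\to\infty}\frac1H\sum_{h=1}^H\vertiii{f\cdot f\circ R_{d+1}^h}_{R_1,\dots,R_d}^{2^d}.
\end{equation}
It is shown in \cite{Host} that these limits exist and define seminorms that do not depend on the order of the $R_j$. It is also shown there that there is a $\sigma$-algebra $\cZ(R_1,\dots,R_d)$ such that $\vertiii f_{R_1,\dots,R_d}=0$ if and only if $\expec(f|\cZ(R_1,\dots,R_d))=0$. For commuting $T_1,T_2$ and $i=1,2$, we set
\[ \cZ_k^{(i)}=\cZ(T_1T_2^{-1},\underbrace{T_i,\dots,T_i}_{k\text{ times}}). \]
For $f\in L^1(\mu)$ we write $f\perp\cZ$ if $\expec(f|\cZ)=0$.
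\end{mydef}

A \emph{$k$-step nilmanifold} is a quotient $G/\Gamma$ of a $k$-step nilpotent Lie group by a discrete cocompact subgroup. A \emph{nilsequence} is a uniform limit of sequences $F(g^nz)$, where $F$ is a continuous function on a nilmanifold $G/\Gamma$, $g\in G$ and $z\in G/\Gamma$. By a \emph{family of degree $k$} we mean either of the following sets of nilsequences:
\begin{itemize}
\item all sequences $e^{2\pi iP(n)}$, where $P$ is a real polynomial of degree at most $k$;
\item all sequences $F(g^nz)$ with $g\in G$ and $z\in G/\Gamma$, for a fixed $k$-step nilmanifold and a fixed $F\in C(G/\Gamma)$.
\end{itemize}

\begin{mydef}\label{def:good}
A complex sequence $(c_n)$ is \emph{$0$-good} if $\av c_n\psi(n)$ converges for every nilsequence $\psi$. It is \emph{$(\ell+1)$-good} if, for every measure preserving system $(Y,\nu,R)$ and every bounded measurable $h$ on $Y$, the sequence $(c_nh(R^ny))$ is $\ell$-good for all $y$ outside a $\nu$-null set.
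\end{mydef}

Thus $(c_n)$ is $\ell$-good when the averages
\[ \av c_n\,h_1(R_1^ny_1)\cdots h_\ell(R_\ell^ny_\ell)\,\psi(n) \]
converge, with each $y_j$ taken from a set of full measure that is fixed before the later systems and the nilsequence are chosen. Our main result is the following.

\begin{theorem}\label{main}
Let $T_1,T_2$ be commuting invertible measure preserving transformations of a probability space $(X,\mathcal F,\mu)$. Let $f_i\in L^{r_i}(\mu)$, where $1\le r_i\le\infty$ and $1/r_1+1/r_2\le1$, and put
\[ W_N(f_1,f_2,x,\psi)=\av f_1(T_1^nx)f_2(T_2^nx)\psi(n). \]
There is a set $X_{f_1,f_2}$ of full measure such that the following statements hold for every $x\in X_{f_1,f_2}$.
\begin{enumerate}
\item (Uniform Wiener-Wintner Theorem) Let $k\geq1$. If $f_1\perp\cZ^{(1)}_{k+1}$ or $f_2\perp\cZ^{(2)}_{k+1}$, then for every family $\cN$ of degree $k$,
\[ \lim_{N\to\infty}\sup_{\psi\in\cN}|W_N(f_1,f_2,x,\psi)|=0. \]
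\item (General Convergence) $W_N(f_1,f_2,x,\psi)$ converges for every nilsequence $\psi$.
\item (Multiterm Return Times Theorem) The sequence $f_1(T_1^nx)f_2(T_2^nx)$ is $\ell$-good for every $\ell\ge1$.
\end{enumerate}
\end{theorem}

This goes beyond the earlier results in two ways.
\begin{itemize}
\item The transformations are only required to commute. To our knowledge, (1) and (2) are new already for $\psi(n)=e^{2\pi int}$, and (3) already for $\ell=1$ and $\psi=1$.
\item Statement (3) is a common extension of the double return times theorem \cite{ZKdouble} and the multiterm theorems \cite{Rudolph,ZKcubes}, for averages over $[1,N]$. Even for powers of one transformation, it is contained in neither.
\end{itemize}

To recover Theorems \ref{thm:ADM} and \ref{thm:ZK}, take $T_1=T^a$ and $T_2=T^b$. The terms in \eqref{box} are nonnegative and even in $h$. So replacing $R_{d+1}$ by $R_{d+1}^m$, $m\ne0$, multiplies the left side by at most $|m|$. By symmetry the same holds in each position. It follows that $f\perp\cZ_{k+1}$ implies $f\perp\cZ^{(i)}_{k+1}$.

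The proof has an analytic part and a dynamical part. Section \ref{sec:ineq} lists the inequalities that they need. In Section \ref{sec:one} we prove that the unweighted averages \eqref{double} converge almost everywhere. The method of that section is taken from \cite{OAIvar}: the matrix energy, the mixed trace inequality, the heat flow with its auxiliary one-edge energies, and the switching and rescaling of the dual function all come from there. The main theorem of \cite{OAIvar} concerns the odd kernel $1/t$, whereas we need kernels of nonzero integral. We reach them by integrating the energy against a Gaussian in the sum of the centers, and we give the argument in full.

The unweighted theorem handles one frequency $t$ at a time, but it does not directly give a common null set. For that, we show in Section \ref{sec:return} that almost every diagonal point $(x,x)$ stays generic when it is repeatedly paired with a typical point of its own limit measure. We then show that this property survives products with typical points of arbitrary systems. The property is in the spirit of Rudolph's fully generic sequences \cite{Rudolph}. The idea of checking the orthogonality criterion of \cite{BFKO} by means of a bilinear pointwise theorem is due to Zorin-Kranich \cite{ZKdouble}, who also connected multiterm return times with cube spaces \cite{ZKcubes}. In Section \ref{sec:nil} we pass from typical points to all points of a nilsystem by completing a cube, and prove (2) and (3). No structure theorem for the pair $T_1,T_2$ is needed. Statement (1) is proved in Section \ref{sec:uniform}.

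All measures are probability measures and all transformations are invertible, apart from the use of Lebesgue measure in Section \ref{sec:one} and of spectral measures. A \emph{topological system} $(\Omega,\sigma)$ is a compact metric space with a homeomorphism, and products of such systems carry the product map. A point $\omega\in\Omega$ is \emph{generic} if $\av\delta_{\sigma^n\omega}$ converges in the weak$^*$ topology. The limit is an invariant measure, not necessarily ergodic, which we denote by $\lambda_\omega$. Constants $C$ are absolute unless they carry a subscript.

\section{Some Inequalities}\label{sec:ineq}

The three lemmas of this section are proved in the appendix. The first two are, up to constants, from \cite[Section 3]{OAIvar}.

For a rectangular complex matrix $M$, let
\[ \|M\|_3^3=\tr(M^*M)^{3/2}=\tr(MM^*)^{3/2}. \]
Let $A\ge0$. A Hermitian matrix $B$ is \emph{supported on $A$} if its range is contained in that of $A$. In this case we choose an orthonormal basis of the range of $A$ consisting of eigenvectors, with eigenvalues $\alpha_i>0$, and set
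\[ Q_A(B)=\sum_{i,j}\frac{|B_{ij}|^2}{\sqrt{\alpha_i}+\sqrt{\alpha_j}}. \]
We write $Q_A(B,B')$ for the associated real symmetric bilinear form.

\begin{lemma}\label{lem:matrix}
\begin{enumerate}
\item[(a)] On the matrices $A\geq0$ with a given range, the function $\tr A^{3/2}$ is smooth. Its first and second derivatives are $B\mapsto\frac32\tr(A^{1/2}B)$ and $(B,B')\mapsto\frac32Q_A(B,B')$.
\item[(b)] If $c>0$, $0\le A\le cA'$ and $B$ is supported on $A$, then $Q_{A'}(B)\le\sqrt c\,Q_A(B)$.
\item[(c)] If $-cA\le B\le cA$, then $|\tr(A^{1/2}B)|\le c\tr A^{3/2}$ and $Q_A(B)\le c^2\tr A^{3/2}$.
\item[(d)] The function $M\mapsto\|M\|_3^3$ is $C^1$. Its derivative in the direction $M'$ is at most
\[ 3\sum_{i,j}|M'_{ij}|\,\|\mathrm{row}_i(M)\|_2\,\|\mathrm{col}_j(M)\|_2 \]
in absolute value.
\end{enumerate}
\end{lemma}

\begin{lemma}[Mixed trace inequality]\label{lem:trace}
For $v\in\ZZ/3\ZZ$, let $A_v$ and $H_v$ be square matrices of the same size, with $H_v$ Hermitian of operator norm at most $2$. Let $N_v$ be the block row $[A_v\ \ A_{v-1}^*]$. Then
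\[ |\tr(H_0A_0H_1A_1H_2A_2)|\le6\sum_vQ_{N_v^*N_v}(N_v^*H_vN_v). \]
\end{lemma}

The last lemma is a quantitative form of the orthogonality criterion of Bourgain, Furstenberg, Katznelson and Ornstein \cite{BFKO} (see also \cite{LMM}). Its proof follows theirs.

\begin{lemma}\label{lem:BFKO}
For every $\delta\in(0,1)$ there is $\eta>0$ with the following property. Let $\omega$ be a generic point of a topological system $(\Omega,\sigma)$, let $\Phi\in C(\Omega)$ with $|\Phi|\le1$, and suppose that
\[ \int\limsup_{N\to\infty}\left|\av\Phi(\sigma^n\omega)\overline{\Phi(\sigma^n\xi)}\right|d\lambda_\omega(\xi)<\eta. \]
Then for every measure preserving system $(Y,\nu,R)$ and every measurable $h$ with $|h|\le1$,
\[ \nu\left\{y:\limsup_{N\to\infty}\left|\av\Phi(\sigma^n\omega)h(R^ny)\right|>\delta\right\}\le\delta. \]
\end{lemma}

\section{Case when $\psi=1$}\label{sec:one}

\begin{theorem}\label{thm:pointwise}
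Let $T_1,T_2$ be commuting measure preserving transformations of $(X,\mathcal F,\mu)$, and let $f_1,f_2\in L^\infty(\mu)$. Then the averages \eqref{double} converge for $\mu$-a.e. $x$.
\end{theorem}

We will construct an energy of three matrices that decreases with the scale. Its rate of decrease controls the scale derivative of a smoothed version of \eqref{double}. This bounds the number of oscillations of the smoothed averages, and the theorem follows by transference and approximation.

Let $\gamma_s(u)=(2\pi s)^{-1/2}e^{-u^2/(2s)}$, so that $\partial_s\gamma_s=\frac12\gamma_s''$ and $\gamma_s\le\sqrt2\,\gamma_{2s}$. Fix a finite set $V\subset\ZZ$. For $u\in\RR$ and $p=(p_0,p_1,p_2)\in\RR^3$, put
\[ D_s(u)=\diag(\gamma_s(u-n))_{n\in V},\qquad \rho_s(p)=\gamma_{2s}(p_0+p_1+p_2), \]
and write $\partial_i=\partial/\partial p_i$. Given $V\times V$ matrices $P_1,P_2$, form the block row
\begin{equation}\label{star}
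M=D_s(p_0)^{1/2}\left[P_1D_{2s}(p_1)^{1/2}\quad P_2D_{2s}(p_2)^{1/2}\right],
\end{equation}
and define
\[ e_s(P_1,P_2)=\int_{\RR^3}\|M\|_3^3\,\rho_s\,dp,\qquad
\mathcal D_s(P_1,P_2)=\int_{\RR^3}Q_{M^*M}\big(\partial_0(M^*M)\big)\rho_s\,dp. \]
Finally, let $\tilde e_s(P_1,P_2)=e_s(P_1,P_2)+e_s(P_1,0)+e_s(0,P_2)$.

\begin{lemma}\label{lem:heat}
The function $s\mapsto\tilde e_s(P_1,P_2)$ is $C^1$ on $(0,\infty)$, and $\frac{d}{ds}\tilde e_s(P_1,P_2)\le-\frac34\mathcal D_s(P_1,P_2)$.
\end{lemma}

\begin{proof}
For the moment, replace the variances $s,2s,2s$ in \eqref{star} by independent variables $s_0,s_1,s_2$. The rank of $M$ does not depend on the $p_i$ and $s_i$. Hence the nonzero eigenvalues of $M^*M$ stay locally away from $0$, and $E=\|M\|_3^3$ is smooth in all six variables.

Put $A=M^*M$ and $B=MM^*=B_1+B_2$, where
\[ B_i=D_{s_0}(p_0)^{1/2}P_iD_{s_i}(p_i)P_i^*D_{s_0}(p_0)^{1/2}. \]
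We have $A=L^*D_{s_0}(p_0)L$ with $L$ independent of $(p_0,s_0)$. So the range of $A$ is independent of $(p_0,s_0)$, and $\partial_{s_0}A=\frac12\partial_0^2A$. Likewise, the range of $B$ is independent of $(p_1,s_1,p_2,s_2)$, we have $\partial_{s_i}B=\frac12\partial_i^2B$ for $i=1,2$, and $\partial_1\partial_2B=0$. Since $E=\tr A^{3/2}=\tr B^{3/2}$, Lemma \ref{lem:matrix}(a) gives
\begin{align*}
\partial_{s_0}E&=\tfrac12\partial_0^2E-\tfrac34Q_A(\partial_0A),\\
\partial_{s_i}E&=\tfrac12\partial_i^2E-\tfrac34Q_B(\partial_iB_i)\qquad(i=1,2),\\
\partial_1\partial_2E&=\tfrac32Q_B(\partial_1B_1,\partial_2B_2).
\end{align*}

The ratios $\gamma_s'/\gamma_s$ and $\gamma_s''/\gamma_s$ are polynomials. By Lemma \ref{lem:matrix}(c), the derivatives $\partial_iE$ and all terms in these identities are therefore bounded by $E$ times a polynomial in $|p|$, locally uniformly in the variances. The $i$-th block of $M$ has Gaussian decay in $(p_0,p_i)$, so $E\rho_s$ has Gaussian decay on $\RR^3$. Thus we may differentiate under the integral sign and integrate by parts.

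Now set $(s_0,s_1,s_2)=(s,2s,2s)$, and let
\[ \beta=\int E\,\gamma_{2s}''(p_0+p_1+p_2)\,dp,\qquad q_i=\int Q_B(\partial_iB_i)\,\rho_s\,dp\quad(i=1,2). \]
Since $\rho_s$ depends only on $p_0+p_1+p_2$, each of the integrals $\int(\partial_i^2E)\rho_s$, $\int(\partial_1\partial_2E)\rho_s$ and $\int E\,\partial_s\rho_s$ equals $\beta$. The first two identities give
\begin{equation}\label{energyidentity}
\frac d{ds}e_s(P_1,P_2)=\tfrac72\beta-\tfrac34\mathcal D_s(P_1,P_2)-\tfrac32(q_1+q_2).
\end{equation}
The third identity and the Cauchy-Schwarz inequality give $\beta\le\frac34(q_1+q_2)$. Therefore
\[ \frac d{ds}e_s(P_1,P_2)\le-\tfrac34\mathcal D_s(P_1,P_2)+\tfrac98(q_1+q_2). \]
For the pair $(P_1,0)$, the third identity shows that the corresponding $\beta$ vanishes. So \eqref{energyidentity} for that pair, and Lemma \ref{lem:matrix}(b) with $B_1\le B$, give
\[ \frac d{ds}e_s(P_1,0)\le-\tfrac32\int Q_{B_1}(\partial_1B_1)\rho_s\,dp\le-\tfrac32q_1. \]
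In the same way $\frac d{ds}e_s(0,P_2)\le-\frac32q_2$. We add the three inequalities.
\end{proof}

For $V\times V$ matrices $F_0,F_1,F_2$, indexed by $\ZZ/3\ZZ$, and for $m\geq0$, put
\[ \cE_s(F_0,F_1,F_2)=\sum_v\tilde e_s(F_v,F_{v-1}^*),\qquad g_{m,s}=s^{m/2}\gamma_{4s}^{(m)}. \]

\begin{lemma}\label{lem:form}
For every integer $m\ge3$ and every $s>0$,
\[ \left|\sum_{n_0,n_1,n_2\in V}F_0(n_0,n_1)F_1(n_1,n_2)F_2(n_2,n_0)\,g_{m,s}(n_0+n_1+n_2)\right|\le-C_m\,s\,\frac d{ds}\cE_s(F_0,F_1,F_2). \]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:trace} to
\[ A_v=D_{2s}(p_v)^{1/2}F_vD_{2s}(p_{v+1})^{1/2},\qquad H_v=\sqrt s\,D_s'(p_v)D_{2s}(p_v)^{-1}, \]
where the prime denotes the derivative in $p_v$. The diagonal entries of $H_v$ have the form $-\sqrt2\,ue^{-u^2/4}$, so $\|H_v\|\le2$. We have $N_v=D_{2s}(p_v)^{1/2}L_v$, where
\[ L_v=\left[F_vD_{2s}(p_{v+1})^{1/2}\quad F_{v-1}^*D_{2s}(p_{v-1})^{1/2}\right]. \]
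The matrix \eqref{star} for the pair $(F_v,F_{v-1}^*)$ and the centers $(p_v,p_{v+1},p_{v-1})$ is $M_v=D_s(p_v)^{1/2}L_v$. Hence
\[ M_v^*M_v\le\sqrt2\,N_v^*N_v,\qquad N_v^*H_vN_v=\sqrt s\,\partial_v(M_v^*M_v). \]
Let $\tau(p)=\tr(H_0A_0H_1A_1H_2A_2)$. Since $\rho_s$ is symmetric in the centers, Lemmas \ref{lem:trace}, \ref{lem:matrix}(b) and \ref{lem:heat} yield
\begin{equation}\label{tracebound}
\int|\tau|\rho_s\,dp\le Cs\sum_v\mathcal D_s(F_v,F_{v-1}^*)\le-Cs\frac d{ds}\cE_s(F_0,F_1,F_2).
\end{equation}
On the other hand,
\[ \tau(p)=s^{3/2}\sum_{n_0,n_1,n_2}F_0(n_0,n_1)F_1(n_1,n_2)F_2(n_2,n_0)\prod_v\gamma_s'(p_v-n_v). \]
The function $\kappa(p)=s^{(m-3)/2}\gamma_s^{(m-3)}(p_0+p_1+p_2)$ satisfies $|\kappa|\le C_m\rho_s$. Integrating by parts once in each variable and using $\gamma_s*\gamma_{s'}=\gamma_{s+s'}$, we find
\[ s^{3/2}\int\kappa(p)\prod_v\gamma_s'(p_v-n_v)\,dp=-g_{m,s}(n_0+n_1+n_2). \]
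So the sum in the lemma equals $-\int\tau\kappa\,dp$, and \eqref{tracebound} applies.
\end{proof}

\begin{lemma}\label{lem:jump}
Let $s\ge1$ and $0<\delta\le1$. Suppose the entries of $F_1,F_2$ are bounded by $1$ in modulus, and those of $F_0,F_0'$ by $\delta$. Then $0\le\cE_s(F_0,F_1,F_2)\le C|V|^2$, and
\[ |\cE_s(F_0,F_1,F_2)-\cE_s(F_0',F_1,F_2)|\le C\delta\sum_{n,n'\in V}|F_0(n,n')-F_0'(n,n')|. \]
\end{lemma}

\begin{proof}
For $s\ge1$ we have $\sum_{n\in\ZZ}\gamma_s(u-n)\le C$. Also, for $i=1,2$,
\begin{equation}\label{massone}
\int\gamma_s(p_0-n)\gamma_{2s}(p_i-n')\rho_s(p)\,dp=1.
\end{equation}
Consider any of the nine terms $e_s(P_1,P_2)$ in $\cE_s$. The Hilbert-Schmidt norm of its matrix $M$ is at most $C$. So $\|M\|_3^3\le C\|M\|_{HS}^2$, and \eqref{massone} gives the first claim.

For the second claim, suppose that the block $P_i$ is $F_0$ or $F_0^*$, and move $F_0$ to $F_0'$ along a line segment. On this segment, row $n$ of $M$ has norm at most $C\gamma_s(p_0-n)^{1/2}$, and column $n'$ of the $i$-th block has norm at most $C\delta\gamma_{2s}(p_i-n')^{1/2}$. By Lemma \ref{lem:matrix}(d), $\|M\|_3^3$ changes by at most
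\[ C\delta\sum_{n,n'}|P_i(n,n')-P_i'(n,n')|\,\gamma_s(p_0-n)\gamma_{2s}(p_i-n'), \]
where $P_i'$ is the new block. We integrate against $\rho_s$ and use \eqref{massone}.
\end{proof}

Let $\mathcal K$ be the linear span of $\gamma_4-2\gamma_4''$ and the functions $\gamma_4^{(m)}$, $m\ge3$. For a function $K$ on $\RR$, put $K_s(u)=s^{-1/2}K(u/\sqrt s)$. Then $(\gamma_4^{(m)})_s=g_{m,s}$, and
\[ s\,\partial_sg_{m,s}=\tfrac m2g_{m,s}+2g_{m+2,s},\qquad\text{so that}\qquad s\,\partial_s(g_{0,s}-2g_{2,s})=-4g_{4,s}. \]
Thus for $K\in\mathcal K$, the function $s\,\partial_sK_s$ is a finite linear combination, with constant coefficients, of the $g_{m,s}$ with $m\ge3$.

\begin{lemma}\label{lem:dense}
$\mathcal K$ is dense in $L^1(\RR)$.
\end{lemma}

\begin{proof}
Suppose $\phi\in L^\infty(\RR)$ annihilates $\mathcal K$. The function $w(t)=\int\phi(u)\gamma_4(u+t)\,du$ is entire and bounded on $\RR$, and $w^{(m)}(0)=0$ for $m\ge3$. It is therefore a bounded polynomial, that is, a constant. Since $w(0)=2w''(0)$, it is $0$. Thus $\phi$ annihilates every derivative of $\gamma_4$, and $\phi=0$ by the completeness of the Hermite polynomials in $L^2(\gamma_4\,du)$.
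\end{proof}

For a continuous function $s\mapsto a_s$ on $[1,\infty)$, write
\[ \Var_{J,S}(a_s)=\max_{1\le s_0\le\dots\le s_J\le S}\ \sum_{j=1}^J|a_{s_j}-a_{s_{j-1}}|. \]

\begin{lemma}\label{lem:var}
Let $K\in\mathcal K$, let the entries of $F_1,F_2$ be bounded by $1$ in modulus, and put
\[ b_s(n_0,n_1)=\sum_{n_2\in V}F_1(n_1,n_2)F_2(n_2,n_0)K_s(n_0+n_1+n_2). \]
Then $\sum_{n_0,n_1\in V}\Var_{J,S}(b_s(n_0,n_1))\le C_K\sqrt J\,|V|^2$ for all $J\geq1$ and $S>1$.
\end{lemma}

\begin{proof}
Let $\delta=J^{-1/2}$. For each $(n_0,n_1)$, choose maximizing scales $s_j$, and numbers $\epsilon_j$ of modulus one such that $\epsilon_j(b_{s_j}-b_{s_{j-1}})\ge0$. Set $F_0^s(n_0,n_1)=\delta\epsilon_j$ for $s_{j-1}\le s<s_j$, and $F_0^s(n_0,n_1)=0$ for all other $s$. Each entry of $F_0^s$ changes at most $J+1$ times, each time by at most $2\delta$.

Let $1=t_0<\dots<t_I=S$ be a list containing all the chosen scales, so that $F_0^s$ is constant on each $[t_{i-1},t_i)$. We suppress $F_1,F_2$ in $\cE_s$. By Lemma \ref{lem:form} and then Lemma \ref{lem:jump},
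\begin{align*}
\delta\sum_{n_0,n_1}\Var_{J,S}(b_s(n_0,n_1))&=\int_1^S\sum_{n_0,n_1}F_0^s(n_0,n_1)\,\partial_sb_s(n_0,n_1)\,ds\\
&\le C_K\sum_{i=1}^I\left(\cE_{t_{i-1}}(F_0^{t_{i-1}})-\cE_{t_i}(F_0^{t_{i-1}})\right)\\
&\le C_K\left(\cE_1(F_0^1)+\sum_{i=1}^{I-1}\left|\cE_{t_i}(F_0^{t_i})-\cE_{t_i}(F_0^{t_{i-1}})\right|\right)\\
&\le C_K(1+J\delta^2)|V|^2.
\end{align*}
Dividing by $\delta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
We may assume $|f_1|,|f_2|\le1$. Fix $K\in\mathcal K$ and let
\[ a_s(x)=\sum_{n\in\ZZ}K_s(n)f_1(T_1^nx)f_2(T_2^nx). \]
Apply Lemma \ref{lem:var} with $V=[-3H,3H]\cap\ZZ$ and
\[ F_1(n_1,n_2)=f_1(T_1^{n_1+n_2}T_2^{-n_1}x),\qquad F_2(n_2,n_0)=f_2(T_1^{-n_0}T_2^{n_0+n_2}x). \]
For $|n_0|,|n_1|\le H$, the substitution $n=n_0+n_1+n_2$ shows that
\[ |b_s(n_0,n_1)-a_s(T_1^{-n_0}T_2^{-n_1}x)|\le\sum_{|n|>H}|K_s(n)|. \]
The right side tends to $0$ as $H\to\infty$, uniformly for $1\le s\le S$. We integrate in $x$, divide by $(2H+1)^2$, and let first $H$ and then $S$ tend to infinity. This gives
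\[ \int\sup_S\Var_{J,S}(a_s(x))\,d\mu(x)\le C_K\sqrt J. \]
If $a_s(x)$ has no limit as $s\to\infty$, then there is $\epsilon(x)>0$ such that the integrand is at least $\epsilon(x)J$ for every $J$. By Fatou's lemma, this happens only on a null set.

By convergence of Riemann sums,
\[ \limsup_{N\to\infty}\left|a_{N^2}(x)-\av f_1(T_1^nx)f_2(T_2^nx)\right|\le\|K-\mathbf 1_{(0,1]}\|_{L^1(\RR)}. \]
By Lemma \ref{lem:dense}, we can let $K$ run through a sequence in $\mathcal K$ along which the right side tends to $0$. So the averages \eqref{double} form a Cauchy sequence for almost every $x$.
\end{proof}

\section{Case when the weight is a return times sequence}\label{sec:return}

We now introduce the property of the diagonal points from which statements (2) and (3) of Theorem \ref{main} will follow. It refers only to the given system, and this is what produces a single null set.

\begin{mydef}
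For a topological system $(\Omega,\sigma)$, let $\cG_0(\Omega)$ be the set of generic points. Define inductively, for all topological systems at once,
\[ \cG_{\ell+1}(\Omega)=\left\{\omega\in\cG_0(\Omega):(\omega,\xi)\in\cG_\ell(\Omega\times\Omega)\text{ for $\lambda_\omega$-a.e. }\xi\right\}, \]
and put $\cG_\infty(\Omega)=\bigcap_\ell\cG_\ell(\Omega)$.
\end{mydef}

\begin{lemma}\label{lem:basic}
For every $\ell\geq0$, the following hold.
\begin{enumerate}
\item[(a)] $\cG_\ell(\Omega)$ is a Borel set.
\item[(b)] A continuous equivariant map $\pi:\Omega\to\Omega'$ sends $\cG_\ell(\Omega)$ into $\cG_\ell(\Omega')$.
\item[(c)] If $\Omega_0\subset\Omega$ is closed and $\sigma\Omega_0=\Omega_0$, then $\cG_\ell(\Omega_0)=\Omega_0\cap\cG_\ell(\Omega)$.
\item[(d)] $\cG_{\ell+1}(\Omega)\subset\cG_\ell(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three statements follow by induction on $\ell$. For (a), the set $\cG_0(\Omega)$ and the map $\omega\mapsto\lambda_\omega$ are Borel, so $\omega\mapsto(\delta_\omega\times\lambda_\omega)(E)$ is Borel for every Borel set $E\subset\Omega\times\Omega$. For (b), use $\lambda_{\pi\omega}=\pi_*\lambda_\omega$ and the induction hypothesis for $\pi\times\pi$. For (c), note that $\lambda_\omega$ is carried by $\Omega_0$ when $\omega\in\Omega_0$. Statement (d) follows from (b) for the projection $(\omega,\xi)\mapsto\omega$.
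\end{proof}

\begin{theorem}\label{thm:diagonal}
Let $T_1,T_2$ be commuting homeomorphisms of a compact metric space $X$ that preserve a Borel measure $\mu$. Then, for the map $T_1\times T_2$, we have $(x,x)\in\cG_\infty(X\times X)$ for $\mu$-a.e. $x$.
\end{theorem}

\begin{proof}
We show that $(x,x)\in\cG_\ell(X\times X)$ almost everywhere by induction on $\ell$, for all such systems at once. The case $\ell=0$ follows from Theorem \ref{thm:pointwise}, since countably many functions $f_1\otimes f_2$ span a dense subspace of $C(X\times X)$.

Assume the claim for $\ell$. On $\tilde X=X^3$, consider the measure $\tilde\mu=\int\delta_x\times\lambda_{(x,x)}\,d\mu(x)$. For continuous $f_0,f_1,f_2$,
\[ \int f_0\otimes f_1\otimes f_2\,d\tilde\mu=\lim_{N\to\infty}\av\int f_0\cdot f_1\circ T_1^n\cdot f_2\circ T_2^n\,d\mu. \]
So $\tilde\mu$ is the Furstenberg self-joining, and the formula shows that it is invariant under the commuting maps $\tilde T_i=T_i\times T_i\times T_i$. By the induction hypothesis, $(\tilde x,\tilde x)\in\cG_\ell(\tilde X\times\tilde X)$ for $\tilde\mu$-a.e. $\tilde x$. The map
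\[ \big((x_0,x_1,x_2),(x_0',x_1',x_2')\big)\longmapsto\big((x_0,x_0'),(x_1,x_2')\big) \]
intertwines $\tilde T_1\times\tilde T_2$ with $(T_1\times T_2)\times(T_1\times T_2)$. By Lemma \ref{lem:basic}(b), the point $((x,x),(x_1,x_2))$ lies in $\cG_\ell(X^2\times X^2)$ for $\tilde\mu$-a.e. $(x,x_1,x_2)$. By the definition of $\tilde\mu$, this is the claim for $\ell+1$.
\end{proof}

\begin{theorem}\label{thm:product}
Let $\ell\ge0$ and $\omega\in\cG_{\ell+1}(\Omega)$. Let $(Y,R)$ be a topological system with an invariant measure $\nu$. Then $(\omega,y)\in\cG_\ell(\Omega\times Y)$ for $\nu$-a.e. $y$. In particular, if $\omega\in\cG_\infty(\Omega)$, then $(\omega,y)\in\cG_\infty(\Omega\times Y)$ for $\nu$-a.e. $y$.
\end{theorem}

\begin{proof}[Proof for $\ell=0$]
Write $\lambda=\lambda_\omega$. For $\Phi\in C(\Omega)$ and $h\in L^2(\nu)$, let $A_N(y)=\av\Phi(\sigma^n\omega)h(R^ny)$ and
\[ O_Y(\Phi,h)=\int\limsup_{N,N'\to\infty}|A_N(y)-A_{N'}(y)|\,d\nu(y). \]
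This is a seminorm in each variable. The Cauchy-Schwarz inequality, the genericity of $\omega$ and Birkhoff's theorem give
\begin{equation}\label{Obound}
O_Y(\Phi,h)\le2\|\Phi\|_{L^2(\lambda)}\|h\|_{L^2(\nu)}.
\end{equation}
So $O_Y$ extends continuously to $L^2(\lambda)\times L^2(\nu)$. It is enough to show that $O_Y$ vanishes identically, because genericity of $(\omega,y)$ can be tested on countably many functions $\Phi\otimes h$. The assumption $\omega\in\cG_1(\Omega)$ tells us that the functional $O_\Omega$, formed with $(Y,\nu,R)=(\Omega,\lambda,\sigma)$, vanishes on pairs of continuous functions, and hence identically.

The modulus of an eigenfunction of $(\Omega,\lambda,\sigma)$ is invariant, so every eigenfunction is a limit of bounded ones. Products and conjugates of bounded eigenfunctions are eigenfunctions or zero. The closed span of the eigenfunctions is therefore the $L^2$ space of a $\sigma$-algebra, and bounded functions are dense in its orthogonal complement. Thus it suffices to prove $O_Y(\Psi,\cdot)=0$ in two cases.

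\medskip\noindent\textbf{Case I: When $\Psi\neq0$ and $\Psi\circ\sigma=\zeta\Psi$ for a constant $\zeta$.}
Let $\Phi\in C(\Omega)$. We have $O_\Omega(\Phi,\overline\Psi)=0$, and $\overline{\Psi(\sigma^n\xi)}=\zeta^{-n}\overline{\Psi(\xi)}$ is nonzero on a set of positive measure. Hence $\av\Phi(\sigma^n\omega)\zeta^{-n}$ converges. It follows that $O_Y(\Phi,h)=0$ whenever $h=\zeta\,h\circ R$. By continuity, $O_Y(\Psi,h)=0$ for these $h$.

Next let $h=h_1-\zeta\,h_1\circ R$ with $h_1$ bounded. Shifting the summation index gives
\[ O_Y(\Phi,h)=O_Y(\Phi-\zeta\,\Phi\circ\sigma^{-1},h_1) \]
for $\Phi\in C(\Omega)$. By continuity, $O_Y(\Psi,h)=O_Y(0,h_1)=0$. Functions $h$ of these two kinds span a dense subspace of $L^2(\nu)$.

\medskip\noindent\textbf{Case II: When $|\Psi|\le1$ and $\Psi$ is orthogonal to all eigenfunctions.}
Fix $\delta\in(0,1)$, and let $\eta$ be given by Lemma \ref{lem:BFKO}. Choose $\Phi\in C(\Omega)$ with $|\Phi|\le1$ and $\|\Phi-\Psi\|_{L^2(\lambda)}<\min(\delta,\eta)$, and put $c_n=\Phi(\sigma^n\omega)$. For $|\zeta|=1$ and any $H$, genericity gives
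\[ \limsup_{N\to\infty}\left|\av c_n\zeta^{-n}\right|\le\int\left|\frac1H\sum_{m=1}^H\zeta^{-m}\,\Phi\circ\sigma^m\right|d\lambda. \]
By the mean ergodic theorem, the right side tends to $0$ as $H\to\infty$ unless $\zeta$ is one of the countably many eigenvalues. The spectral measure $m_\Psi$ of $\Psi$ has no atoms. So by dominated convergence,
\[ \left\|\av c_n\,\overline{\Psi\circ\sigma^n}\right\|_{L^2(\lambda)}^2=\int\left|\av c_n\zeta^{-n}\right|^2dm_\Psi(\zeta)\longrightarrow0. \]
The averages $\av c_n\overline{\Phi(\sigma^n\xi)}$ converge for $\lambda$-a.e. $\xi$, because $\omega\in\cG_1(\Omega)$. By the last display, their limit has $L^1(\lambda)$ norm at most $\|\Phi-\Psi\|_{L^2(\lambda)}<\eta$. Lemma \ref{lem:BFKO} now gives $O_Y(\Phi,h)\le4\delta$ whenever $|h|\le1$. By \eqref{Obound}, $O_Y(\Psi,h)\le6\delta$. Since $\delta$ is arbitrary and bounded functions are dense in $L^2(\nu)$, we conclude that $O_Y(\Psi,\cdot)=0$.
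\end{proof}

\begin{proof}[Proof for $\ell\ge1$]
Assume the theorem for $\ell-1$ and all systems. Since $\omega\in\cG_1(\Omega)$, the point $(\omega,y)$ is generic for $\nu$-a.e. $y$. Define a measure on $\Omega\times Y\times Y$, with coordinates $(\xi,y',y)$, by
\[ \theta=\int\lambda_{(\omega,y)}\times\delta_y\,d\nu(y). \]
For continuous $\Phi,h',h$, dominated convergence gives
\[ \int\Phi\otimes h'\otimes h\,d\theta=\lim_{N\to\infty}\av\Phi(\sigma^n\omega)\int h'\circ R^n\cdot h\,d\nu. \]
So the first marginal of $\theta$ is $\lambda_\omega$, and $\theta$ is invariant under $\mathrm{Id}\times R\times R$. Disintegrate $\theta=\int\delta_\xi\times\theta_\xi\,d\lambda_\omega(\xi)$. By uniqueness of disintegration, almost every $\theta_\xi$ is invariant under $R\times R$.

For $\lambda_\omega$-a.e. $\xi$ we have $(\omega,\xi)\in\cG_\ell(\Omega^2)$. We apply the induction hypothesis to this point and the system $(Y^2,\theta_\xi,R\times R)$. It shows that $(\omega,\xi,y',y)\in\cG_{\ell-1}(\Omega^2\times Y^2)$ for $\theta_\xi$-a.e. $(y',y)$. This is a Borel condition by Lemma \ref{lem:basic}(a), so it holds for $\theta$-a.e. $(\xi,y',y)$. We return to the definition of $\theta$ and permute the coordinates. For $\nu$-a.e. $y$, we obtain
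\[ \big((\omega,y),(\xi,y')\big)\in\cG_{\ell-1}\big((\Omega\times Y)^2\big)\quad\text{for $\lambda_{(\omega,y)}$-a.e. }(\xi,y'). \]
This says that $(\omega,y)\in\cG_\ell(\Omega\times Y)$.
\end{proof}

\section{Case when the weight is a nilsequence}\label{sec:nil}

We will show that when the second system in Theorem \ref{thm:product} is a nilsystem, no point has to be discarded. For a topological system $(Z,R)$, let $C^{[j]}\subset Z^{2^j}$ be the closure of
\[ \left\{(R^{\epsilon\cdot m}z)_{\epsilon\in\{0,1\}^j}:z\in Z,\ m\in\ZZ^j\right\}, \]
with $C^{[0]}=Z$. We let $R$ act diagonally on powers of $Z$, so that each $C^{[j]}$ is invariant. We use two known facts.

\begin{theorem}[A. Leibman \cite{Leibman}; B. Host, B. Kra, A. Maass {\cite[Theorem 1.2]{HKM}}]\label{thm:HKM}
Let $R$ be a translation on a $k$-step nilmanifold, and let $Z$ be the closure of an orbit. Then $(Z,R)$ is a minimal nilsystem of step at most $k$. For such a system, two points of $C^{[k+1]}$ that agree in all but at most one coordinate are equal.
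\end{theorem}

\begin{theorem}\label{thm:nil}
Let $\omega\in\cG_\infty(\Omega)$, and let $R$ be a translation on a $k$-step nilmanifold $G/\Gamma$. Then $(\omega,z)\in\cG_\infty(\Omega\times G/\Gamma)$ for every $z\in G/\Gamma$.
\end{theorem}

\begin{proof}
Let $Z$ be the orbit closure of $z$. If $u\in C^{[j]}$, then $(u,R^mu)\in C^{[j+1]}$ for every $m\in\ZZ$. Hence $(u,u')\in C^{[j+1]}$ for every $u'$ in the orbit closure of $u$.

We construct points $u_j=(z,v_j)\in C^{[j]}$, with $v_j\in Z^{2^j-1}$, such that
\[ (\omega,v_j)\in\cG_\infty\big(\Omega\times Z^{2^j-1}\big). \]
Start with $u_0=z$, so that $v_0$ is empty. Given $u_j$, choose any invariant measure on its orbit closure. Theorem \ref{thm:product}, applied to $(\omega,v_j)$ and this measure, provides a point $u_j'$ of that orbit closure with $(\omega,v_j,u_j')\in\cG_\infty$. We set $u_{j+1}=(u_j,u_j')$, so that $v_{j+1}=(v_j,u_j')$.

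By Theorem \ref{thm:HKM}, deleting the first coordinate is injective on the compact set $C^{[k+1]}$. It is therefore a homeomorphism onto a closed invariant set $C_*$, and the deleted coordinate is given by a continuous equivariant map $\phi:C_*\to Z$. We have $v_{k+1}\in C_*$ and $\phi(v_{k+1})=z$. By Lemma \ref{lem:basic}(c), $(\omega,v_{k+1})\in\cG_\infty(\Omega\times C_*)$. Lemma \ref{lem:basic}(b), applied to $\mathrm{Id}\times\phi$, finishes the proof.
\end{proof}

\begin{lemma}\label{lem:good}
Let $\ell\ge0$.
\begin{enumerate}
\item[(a)] If $\omega\in\cG_\infty(\Omega)$ and $\Phi\in C(\Omega)$, then the sequence $\Phi(\sigma^n\omega)$ is $\ell$-good.
\item[(b)] Put $d(c,c')=\limsup_{N\to\infty}\av|c_n-c_n'|$. If the sequences $c^{(j)}$ are $\ell$-good and $d(c,c^{(j)})\to0$, then $c$ is $\ell$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Theorem \ref{thm:nil}, the averages of $\Phi(\sigma^n\omega)F(g^nz)$ converge. Taking uniform limits gives the case $\ell=0$. Assume the claim for $\ell$ and all systems, and let $(Y,\nu,R)$ and a bounded $h$ be given. The map $\pi(y)=(h(R^ny))_{n\in\ZZ}$ sends $\nu$ to a shift-invariant measure on $\mathbb D^{\ZZ}$, where $\mathbb D$ is a closed disc. By Theorem \ref{thm:product}, $(\omega,\pi(y))\in\cG_\infty(\Omega\times\mathbb D^\ZZ)$ for $\nu$-a.e. $y$. The sequence $\Phi(\sigma^n\omega)h(R^ny)$ consists of the values of a continuous function along the orbit of this point, so it is $\ell$-good.

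(b) The case $\ell=0$ follows from the Cauchy criterion, since nilsequences are bounded. For the inductive step, discard the union of the null sets in $Y$ that belong to the $c^{(j)}$, and note that multiplication by a bounded sequence is continuous for $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (2) and (3)]
Suppose first that $f_1,f_2$ take values in a closed disc $\mathbb D$. The map
\begin{equation}\label{model}
x\longmapsto\big(f_1(T_1^iT_2^jx),\,f_2(T_1^iT_2^jx)\big)_{(i,j)\in\ZZ^2}\in(\mathbb D^2)^{\ZZ^2}
\end{equation}
intertwines $T_1,T_2$ with the two shifts. So we may assume that $X$ is a compact metric space, $T_1,T_2$ are homeomorphisms, and $f_1,f_2$ are continuous. We apply Theorem \ref{thm:diagonal}, and then Lemma \ref{lem:good}(a) with $\Phi=f_1\otimes f_2$. They show that for almost every $x$, the sequence $c_n(x)=f_1(T_1^nx)f_2(T_2^nx)$ is $\ell$-good for all $\ell\ge0$.

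In general, choose bounded functions $f_i^{(j)}\to f_i$ in $L^{r_i}(\mu)$, and let $c^{(j)}(x)$ be the corresponding sequences. H\"older's inequality and Birkhoff's theorem give
\begin{equation}\label{approx}
\int d\big(c(x),c^{(j)}(x)\big)\,d\mu\le\|f_1-f_1^{(j)}\|_{r_1}\|f_2\|_{r_2}+\|f_1^{(j)}\|_{r_1}\|f_2-f_2^{(j)}\|_{r_2}\longrightarrow0.
\end{equation}
Along a subsequence, $d(c(x),c^{(j)}(x))\to0$ almost everywhere, and Lemma \ref{lem:good}(b) applies.
\end{proof}

\section{Case when $f_1\perp\cZ^{(1)}_{k+1}$ or $f_2\perp\cZ^{(2)}_{k+1}$}\label{sec:uniform}

It remains to prove the uniform statement. We transfer it to $(x,x)$ from the typical points of $\lambda_{(x,x)}$, where the linear theory applies. For a topological system $(\Omega,\sigma)$, an invariant measure $\lambda$ and a real $\Phi\in C(\Omega)$, put
\[ [\Phi]_{0,\lambda}=\int\Phi\,d\lambda,\qquad[\Phi]_{j+1,\lambda}=\lim_{H\to\infty}\frac1H\sum_{h=1}^H[\Phi\cdot\Phi\circ\sigma^h]_{j,\lambda}. \]
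For $j\ge1$ this is the $2^j$-th power of the $j$-th Host-Kra seminorm, so it is nonnegative. If $\lambda$ is an integral of invariant measures $\lambda_x$, then $[\Phi]_{j,\lambda}$ is the integral of $[\Phi]_{j,\lambda_x}$, by induction and dominated convergence.

\begin{theorem}[T. Eisner, P. Zorin-Kranich {\cite[Theorem 1.2]{EZK}}]\label{thm:EZK}
Suppose that $\lambda$ is ergodic and $[\Phi]_{k+1,\lambda}=0$. Let $\cN$ be a family of degree $k$. Then for $\lambda$-a.e. $\xi$,
\[ S_H(\xi):=\sup_{\psi\in\cN}\left|\frac1H\sum_{m=1}^H\Phi(\sigma^m\xi)\psi(m)\right|\longrightarrow0\qquad(H\to\infty). \]
\end{theorem}

The theorem in \cite{EZK} is stated for sufficiently smooth functions along all polynomial sequences in a filtered nilmanifold. It covers both kinds of families, once the continuous function $F$ is approximated uniformly by smooth ones.

\begin{lemma}\label{lem:seminorm}
In the setting of Theorem \ref{thm:diagonal}, let $U=T_1T_2^{-1}$, $\sigma=T_1\times T_2$ and $\lambda=\int\lambda_{(x,x)}\,d\mu(x)$. Then for real $f_1,f_2\in C(X)$ and $j\ge0$,
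\[ \big|[f_1\otimes f_2]_{j,\lambda}\big|\le\vertiii{f_1}_{U,T_1,\dots,T_1}^{2^j}\,\vertiii{f_2}_{U,T_2,\dots,T_2}^{2^j}, \]
where each of $T_1$ and $T_2$ is repeated $j$ times.
\end{lemma}

\begin{proof}
By the mean ergodic theorem,
\[ \int f_1\otimes f_2\,d\lambda=\lim_{N\to\infty}\av\int f_1\circ U^n\cdot f_2\,d\mu=\int\expec(f_1|\mathcal I(U))\,\expec(f_2|\mathcal I(U))\,d\mu, \]
which gives the case $j=0$. To pass from $j$ to $j+1$, apply the inequality to $f_1\cdot f_1\circ T_1^h$ and $f_2\cdot f_2\circ T_2^h$, and average over $1\le h\le H$. By the Cauchy-Schwarz inequality, the average of the right sides is at most
\[ \prod_{i=1}^2\left(\frac1H\sum_{h=1}^H\vertiii{f_i\cdot f_i\circ T_i^h}_{U,T_i,\dots,T_i}^{2^{j+1}}\right)^{1/2}. \]
These seminorms involve $j+1$ transformations. So \eqref{box} gives the required bound as $H\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (1)]
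It is enough to treat one value of $k$. Suppose that $f_1\perp\cZ_{k+1}^{(1)}$; the other case is symmetric. Then $f_1$ is an $L^{r_1}$ limit of bounded functions of the form $f-\expec(f|\cZ^{(1)}_{k+1})$. Every family $\cN$ is uniformly bounded, so by \eqref{approx} we may assume that $f_1,f_2$ are bounded. By linearity we may assume that they are real. The hypothesis now says that $\vertiii{f_1}_{U,T_1,\dots,T_1}=0$, with $k+1$ copies of $T_1$. This seminorm depends only on the joint distribution of the translates of $f_1$. So by \eqref{model}, we may also assume that we are in the setting of Lemma \ref{lem:seminorm}.

Let $\Phi=f_1\otimes f_2$. The lemma gives $[\Phi]_{k+1,\lambda}=0$. Hence, for almost every $x$, the point $\omega=(x,x)$ is generic and $[\Phi]_{k+1,\lambda_\omega}=0$. Fix such an $x$, and let $\cN$ be any family of degree $k$. The quantity $[\Phi]_{k+1,\cdot}$ vanishes for almost every ergodic component of $\lambda_\omega$. By Theorem \ref{thm:EZK}, $S_H\to0$ almost everywhere with respect to $\lambda_\omega$.

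Since $\cN$ is uniformly bounded, the functions $S_H$ are continuous and uniformly bounded. Since $\cN$ is also invariant under shifts,
\[ \sup_{\psi\in\cN}|W_N(f_1,f_2,x,\psi)|\le\av S_H(\sigma^n\omega)+C_{\Phi,\cN}\frac HN. \]
As $N\to\infty$, the right side tends to $\int S_H\,d\lambda_\omega$. This tends to $0$ as $H\to\infty$, by dominated convergence.
\end{proof}

\section*{Appendix}

We prove the three lemmas of Section \ref{sec:ineq}.

\begin{proof}[Proof of Lemma \ref{lem:matrix}]
(a) Restrict to the given range, where $A$ is positive definite and the square root is smooth. The derivative $Z$ of $A^{1/2}$ in the direction $B$ solves $A^{1/2}Z+ZA^{1/2}=B$. So $Z_{ij}=B_{ij}/(\sqrt{\alpha_i}+\sqrt{\alpha_j})$. The derivative of $\tr(A^{1/2})^3$ is then $3\tr(AZ)=\frac32\tr(A^{1/2}B)$. Differentiating once more gives the second formula.

(b) Note that $B$ is also supported on $A'$. In an eigenbasis of $A$ for the whole space, we have $2\tr(A^{1/2}Z^2)=\sum_{i,j}(\sqrt{\alpha_i}+\sqrt{\alpha_j})|Z_{ij}|^2$ for Hermitian $Z$. Completing the square in each entry gives
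\[ Q_A(B)=\sup_{Z=Z^*}\left(2\tr(BZ)-2\tr(A^{1/2}Z^2)\right). \]
The square root is operator monotone, so $Q_A(B)\ge Q_{cA'}(B)=c^{-1/2}Q_{A'}(B)$.

(c) Write $B=A^{1/2}ZA^{1/2}$ with $Z$ Hermitian and $\|Z\|\le c$. The first bound is immediate. The second follows from
\[ \frac{\alpha_i\alpha_j}{\sqrt{\alpha_i}+\sqrt{\alpha_j}}\le\frac{\alpha_i^{3/2}+\alpha_j^{3/2}}4\qquad\text{and}\qquad\sum_j|Z_{ij}|^2\le c^2. \]

(d) For $\epsilon>0$, the derivative of $\tr(M^*M+\epsilon I)^{3/2}$ in the direction $M'$ is $3\operatorname{Re}\tr\big((M^*M+\epsilon I)^{1/2}M^*M'\big)$, by (a). As $\epsilon\to0$, these functions and their derivatives converge locally uniformly. So $\|M\|_3^3$ is $C^1$, with gradient $3M(M^*M)^{1/2}$. The $j$-th columns of $(M^*M)^{1/2}$ and of $M$ have the same norm. By the Cauchy-Schwarz inequality, the $(i,j)$ entry of $M(M^*M)^{1/2}$ is at most $\|\mathrm{row}_i(M)\|_2\|\mathrm{col}_j(M)\|_2$ in modulus.
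\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Take singular value decompositions $A_v=\sum_ia_{v,i}u_{v,i}w_{v,i}^*$ with $a_{v,i}>0$, and set $Z^v_{ki}=w_{v-1,k}^*H_vu_{v,i}$. Each matrix $Z^v$ has operator norm at most $2$. Put
\[ \Theta_v=\sum_{k,i}\frac{a_{v-1,k}^2\,a_{v,i}^2}{a_{v-1,k}+a_{v,i}}\,|Z^v_{ki}|^2. \]
We have $N_v^*N_v\le2A'$, where $A'=\diag(A_v^*A_v,\,A_{v-1}A_{v-1}^*)$. The lower left block of $N_v^*H_vN_v$ is $A_{v-1}H_vA_v$. Its entries with respect to the eigenvectors $u_{v-1,k}$ and $w_{v,i}$ of the two blocks of $A'$ are $a_{v-1,k}a_{v,i}Z^v_{ki}$. By Lemma \ref{lem:matrix}(b),
\begin{equation}\label{theta}
\Theta_v\le Q_{A'}(N_v^*H_vN_v)\le\sqrt2\,Q_{N_v^*N_v}(N_v^*H_vN_v).
\end{equation}

Write $a_i,b_j,c_k$ for the singular values of $A_0,A_1,A_2$. Then
\[ \tr(H_0A_0H_1A_1H_2A_2)=\sum_{i,j,k}a_ib_jc_k\,Z^0_{ki}Z^1_{ij}Z^2_{jk}. \]
Split the sum into the three regions
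\[ \{b_j\le a_i,\ c_k\le a_i\},\qquad\{a_i<b_j,\ c_k\le b_j\},\qquad\{a_i<c_k,\ b_j<c_k\}. \]
In the first region, for fixed $i$, the conditions on $j$ and on $k$ are separate. Since $\|Z^2\|\le2$, this region contributes at most
\[ 2\sum_ia_i\Big(\sum_{j:\,b_j\le a_i}b_j^2|Z^1_{ij}|^2\Big)^{1/2}\Big(\sum_{k:\,c_k\le a_i}c_k^2|Z^0_{ki}|^2\Big)^{1/2}\le2\Theta_1+2\Theta_0. \]
Here we used $2\sqrt{xy}\le x+y$, and $ab^2\le2a^2b^2/(a+b)$ for $0<b\le a$. In the same way, the other two regions contribute at most $2\Theta_1+2\Theta_2$ and $2\Theta_2+2\Theta_0$. The total is at most $4\sum_v\Theta_v$, and \eqref{theta} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:BFKO}]
Fix an integer $J>8/\delta^4$, and let $\tau=\delta/(10J)$ and $\eta=\tau^2$. Write $c_n=\Phi(\sigma^n\omega)$ and
\[ \Delta_N(\xi)=\left|\av c_n\overline{\Phi(\sigma^n\xi)}\right|. \]
Suppose that the set $B\subset Y$ in the conclusion has $\nu(B)>\delta$.

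\medskip\noindent\emph{Choice of scales.}
We choose integers $L_1\le M_1<L_2\le M_2<\dots<L_J\le M_J$. By the hypothesis and Markov's inequality, we can take $L_1$ with $\lambda_\omega\{\sup_{N\ge L_1}\Delta_N\ge\tau\}<\tau$. Given $L_j$, take $M_j$ so large that all $y\in B$ outside a set of measure less than $(\nu(B)-\delta)/J$ satisfy
\begin{equation}\label{large}
\left|\av c_nh(R^ny)\right|>\delta\quad\text{for some }N\in[L_j,M_j].
\end{equation}
The set $E_j=\{\max_{L_j\le N\le M_j}\Delta_N\ge\tau\}$ is closed, and $\lambda_\omega(E_j)<\tau$. Since $\omega$ is generic, we can take $L_{j+1}\ge M_j/\tau$ so that
\begin{equation}\label{rare}
\#\{0\le m<N:\sigma^m\omega\in E_j\}\le\tau N\quad\text{for all }N\ge L_{j+1}.
\end{equation}

The set $B'$ of points that satisfy \eqref{large} for all $j\le J$ has measure greater than $\delta$. Fix an integer $P\ge M_J/\tau$. By averaging, there is $y$ such that $\Lambda=\{0\le m<P:R^my\in B'\}$ has more than $\delta P$ elements. For $m\in\Lambda$ and $j\le J$, choose $N_j(m)\in[L_j,M_j]$ and a number $\epsilon_j(m)$ of modulus one such that
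\begin{equation}\label{correlate}
\sum_{n=1}^{N_j(m)}\epsilon_j(m)\,c_n\,h(R^{m+n}y)\ge\delta N_j(m).
\end{equation}
Let $I_j(m)=\{m+1,\dots,m+N_j(m)\}$.

\medskip\noindent\emph{Choice of layers.}
For $j=J,J-1,\dots,1$ we select a set $\Lambda_j\subset\Lambda$ whose blocks $I_j(m)$ are disjoint subsets of $[1,P]$ of total length at least $\delta P/2$. Suppose that this has been done for all $i>j$. Call $m\in\Lambda$ \emph{admissible} if $m+M_j\le P$ and, for all $i>j$ and $m'\in\Lambda_i$, one of the following holds:
\begin{itemize}
\item $I_j(m)$ and $I_i(m')$ are disjoint;
\item $I_j(m)\subset I_i(m')$ and $\sigma^{m-m'}\omega\notin E_j$.
\end{itemize}
By \eqref{rare}, a block $I_i(m')$ excludes at most $2M_j+\tau N_i(m')\le3\tau N_i(m')$ values of $m$. So at most $\tau P+3J\tau P\le\delta P/2$ values are excluded in all, and at least $\delta P/2$ are admissible. Select the least admissible $m$, then the least admissible number that is at least $m+N_j(m)$, and so on. The selected blocks are disjoint. The corresponding intervals $[m,m+N_j(m))$ cover all admissible numbers, so the total length is at least $\delta P/2$.

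\medskip\noindent\emph{The contradiction.}
Define $u_j$ on $\{1,\dots,P\}$ by $u_j(m+n)=\epsilon_j(m)c_n$ for $m\in\Lambda_j$ and $1\le n\le N_j(m)$, and by $u_j=0$ elsewhere. Let $i>j$ and $m\in\Lambda_j$. Either $u_i$ vanishes on $I_j(m)$, or there is $m'\in\Lambda_i$ with
\[ \Big|\sum_{r\in I_j(m)}u_j(r)\overline{u_i(r)}\Big|=N_j(m)\,\Delta_{N_j(m)}(\sigma^{m-m'}\omega)\le\tau N_j(m). \]
Hence $|\langle u_j,u_i\rangle|\le\tau P$ for $i\ne j$, while $\|u_j\|_2^2\le P$. By \eqref{correlate} and the Cauchy-Schwarz inequality,
\[ \frac{J\delta^2P}2\le\sum_{r=1}^P\sum_{j=1}^Ju_j(r)h(R^ry)\le\sqrt P\,\Big\|\sum_{j=1}^Ju_j\Big\|_2\le P\sqrt{J+J^2\tau}. \]
Thus $\delta^4/4\le1/J+\tau\le2/J$, which contradicts the choice of $J$.
\end{proof}

\noindent\textbf{Remark:} The number of transformations matters only in Theorem \ref{thm:pointwise}. Suppose that the unweighted averages of bounded functions converge almost everywhere for every system of $d$ commuting transformations. Then the proof of Theorem \ref{thm:diagonal} works with $\tilde X=X^{d+1}$, and statements (2) and (3) of Theorem \ref{main} follow for $d$ bounded functions. We do not prove this hypothesis for any $d\ge3$.

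\end{document}
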